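\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title[Mean curvature flow with surgery in families]{Approximation of families of mean curvature flows by smooth flows with surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a surgery for mean curvature flow that depends continuously on the initial hypersurface. It applies in every dimension, to flows with spherical and cylindrical singularities of any type. We use it to approximate compact families of such flows by continuous families of smooth isotopies of bounded curvature. If the initial hypersurfaces are spheres, and only spherical and neck-pinch singularities occur, the isotopies can be made to end at one round sphere. In $\R^3$ this gives a proof by mean curvature flow of the Smale conjecture, first proved by Hatcher, and extends it to spheres invariant under any closed subgroup of $O(3)$.
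\end{abstract}

\maketitle

\section{Introduction}

Surgery replaces a singular mean curvature flow by a smooth object whose topology can be read off. For 2-convex hypersurfaces it was constructed by Huisken--Sinestrari \cite{HS}, Brendle--Huisken \cite{BH} and Haslhofer--Kleiner \cite{HK}. Daniels-Holgate \cite{DH} removed the convexity assumption. Using the canonical neighbourhoods of \cite{CHH,CHHW}, he approximated any flow with only spherical and neck-pinch singularities by flows with surgery that have bounded curvature and vanish in finite time. He deduced a Schoenflies theorem for hypersurfaces of low entropy in $\R^4$.

The restriction to neck-pinches has since been lifted in several ways. Bamler--Lai \cite{BL} found canonical neighbourhoods for all cylindrical singularities. Sz\'ekelyhidi \cite{Sz} constructed a flow with surgery from any mean convex hypersurface. Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS} showed that a flow with cylindrical singularities can be perturbed to have finitely many, all nondegenerate. Closest to the present work, Bamler--Schulze--Wang \cite{BSW} smoothed the space-time track of such a flow so that time becomes a Morse function.

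These results treat one flow at a time. To study a \emph{space} of hypersurfaces, one needs a surgery that varies continuously with the initial condition. Buzano--Haslhofer--Hershkovits \cite{BHH} used surgery to prove that the space of 2-convex spheres is path-connected. For Ricci flow, Bamler--Kleiner \cite{BK1} used flows through singularities in families to prove contractibility theorems.

To see the difficulty, join a dumbbell with a thin neck to a round sphere by a path of initial conditions. At one end of the path a neck must be cut, and at the other there is nothing to cut. Gluing in caps is a discontinuous operation, and nondegenerate singularities cannot appear or disappear without degenerating. There are two ways to restore continuity. One can spread each surgery over a short time and allow it to degenerate, or one can keep the necks as thin tubes and never cut them. We carry out both.

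\subsection{Overview}
Throughout, $n\geq2$ and $0\leq k\leq n-1$. Let $\mathcal E$ be the space of closed, smoothly embedded hypersurfaces of $\R^{n+1}$, with the smooth topology.

\begin{defn}
A singularity is of \emph{type $j$} if one of its tangent flows is the multiplicity one cylinder $\R^j\times\Sp^{n-j}(\sqrt{-2(n-j)t})$. We write $\G_k$ for the set of $M\in\mathcal E$ that admit a unit-regular, cyclic (mod 2), integral Brakke flow whose singularities all have type at most $k$. This flow is unique, and we denote its space-time support by $W(M)$.
\end{defn}

The hypothesis of \cite{DH} is $M\in\G_1$. No convexity is assumed, so necks may pinch both inwards and outwards.

A \emph{$(k,\Lambda)$-flow with surgery} from $M$ is a smooth compact hypersurface of space-time with boundary $M\times\{0\}$. It coincides with the mean curvature flow wherever that flow has $|H|\leq\Lambda$. Elsewhere it is the graph of a uniformly $(k+1)$-concave function with bounded geometry at scale $\Lambda^{-1}$. Definition \ref{def:surgery} gives the details. Our main result is the following.

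\begin{theorem}[Existence of a continuous surgery]\label{thm:main}
The set $\G_k$ is open in $\mathcal E$. There are a continuous function $H_{\min}:\G_k\to(0,\infty)$ and, for each $M\in\G_k$ and $\Lambda\geq H_{\min}(M)$, a $(k,\Lambda)$-flow with surgery $W_\Lambda(M)$ from $M$, such that:
\begin{itemize}
\item $W_\Lambda(M)$ depends continuously on $(M,\Lambda)$ in the smooth topology;
\item $W_\Lambda(gM)=gW_\Lambda(M)$ for every isometry $g$ of $\R^{n+1}$, whenever both sides are defined;
\item as $\Lambda\to\infty$, $W_\Lambda(M)\to W(M)$ in the Hausdorff sense and $\Hm^{n+1}(W_\Lambda(M)\triangle W(M))\to0$, uniformly on compact subsets of $\G_k$.
\end{itemize}
\end{theorem}

As in \cite{BSW}, we mollify the local arrival time. The new analytic input is a pointwise concavity estimate with dimensional constants, valid for all nearby flows. It allows the mollification to be made by a single formula, at a scale comparable to $\Lambda^{-1}$ and without any generic choice.

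The time slices of $W_\Lambda(M)$ can change topology. The next theorem avoids this, and gives a curvature bound and a final time for a whole family at once. By a \emph{family} we mean a continuous map from a compact metric space $S$.

\begin{theorem}[Approximation by smooth flows]\label{thm:smooth}
Let $\{M^s\}_{s\in S}$ be a family in $\G_k$ and let $\eps>0$. There are $T,H_{\mathrm{trig}}<\infty$ and smooth isotopies $\{N^s_t\}_{t\in[0,T]}$ with $N^s_0=M^s$, depending continuously on $s$, such that:
\begin{itemize}
\item $|A|\leq H_{\mathrm{trig}}$ on every $N^s_t$;
\item the space-time track $N^s$ satisfies $\Hm^{n+1}(N^s\triangle W(M^s))<\eps$;
\item $\Hm^n(N^s_T)<\eps$.
\end{itemize}
If $k=1$ and every $M^s$ is connected and simply connected, then $N^s_T$ can be taken to be a round sphere, the same for all $s$.
\end{theorem}

The idea of keeping necks as thin tubes comes from \cite{BHH}. The last assertion rests on the following topological consequence of Theorem \ref{thm:main}.

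\begin{theorem}[Schoenflies theorem in families]\label{thm:top}
Let $G\subset O(n+1)$ be a closed subgroup, possibly trivial. Let $\{M^s\}_{s\in S}$ be a family of connected, simply connected, $G$-invariant hypersurfaces in $\G_1$. Then there are smooth isotopies from $M^s$ to the unit sphere, through $G$-invariant hypersurfaces, that depend continuously on $s$.
\end{theorem}

The proof has two steps. First, the 2-concavity in the surgery region yields negatively curved metrics on $W_\Lambda(M^s)$ and on the region of space-time it encloses. Their exponential maps identify both with linear disc bundles. Second, the domain bounded by $M^s$ is the complement of the first disc in the boundary of the second, so it is a linear disc bundle too. No ordering of the necks is needed, even when they are nested.

By Bamler--Kleiner \cite{BK2} and Brendle \cite{Br}, every embedded 2-sphere in $\R^3$ lies in $\G_1$. This gives the following.

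\begin{corollary}[Equivariant Smale conjecture]\label{cor:smale}
For every closed subgroup $G\subset O(3)$, the space of $G$-invariant smoothly embedded 2-spheres in $\R^3$ is contractible.
\end{corollary}

For trivial $G$ this is Hatcher's theorem \cite{Hat}, which is equivalent to $\mathrm{Diff}(\Sp^3)\simeq O(4)$. We do not use it in the proof. For $n\geq3$, the hypothesis on singularities in Theorem \ref{thm:top} cannot be dropped; see Remark \ref{rem:necessary}.

We note two limitations. Our modifications are not the standard caps of \cite{HK,DH}, for the reason given above. We also do not show that the isotopies of Theorem \ref{thm:top} stay inside $\G_1$ when $n\geq3$.

\subsection{Organisation}
Section 2 states the results we quote, and Section 3 defines the surgery. Section 4 proves the concavity estimate and its stability. Section 5 proves Theorem \ref{thm:main} and the general part of Theorem \ref{thm:smooth}. Section 6 contains the applications. Two standard facts about families of discs are proved in the appendix.

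\section{Preliminaries}

A \emph{flow from $M\in\mathcal E$} is a unit-regular, cyclic (mod 2), integral Brakke flow on $[0,\infty)$ that agrees with the classical flow from $M$ for a short time. See \cite[Section 2]{DH} for these terms. Its support is compact.

\begin{theorem}[Compactness and uniqueness]\label{thm:flows}\
\begin{enumerate}[(a)]
\item Every $M\in\mathcal E$ admits a flow. If $M_i\to M$, then any sequence of flows from $M_i$ has a subsequence converging to a flow from $M$. The supports converge in the Hausdorff sense. The convergence is smooth near every regular point of the limit, including those at $t=0$.
\item If $M\in\G_k$, there is only one flow from $M$. Its singular set has parabolic Hausdorff dimension at most $k$.
\end{enumerate}
\end{theorem}

For (a), see \cite{Il,W05,W09,SW}. For $k=1$, uniqueness is \cite[Theorem 4.1]{DH}. It follows from the non-fattening theorem of \cite{HW} and the connectedness of the regular set \cite{CCMS}, and \cite[Theorem 1.11 and Corollary 1.16]{BL} supply the input for all $k$. The dimension bound is White's stratification \cite{W97}.

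\begin{defn}
A \emph{model of type $j$} is an ancient, unit-regular, integral Brakke flow whose tangent flow at $-\infty$ is the multiplicity one cylinder of type $j$.
\end{defn}

\begin{theorem}[{Models, \cite[Theorems 1.2 and 1.10]{BL}}]\label{thm:models}
Every model is smooth until it vanishes, is convex, and has $H>0$. It is the product of a Euclidean factor, possibly trivial, with either a compact ancient flow or a translating soliton. Any sequence of models of type at most $k$ has a subsequence converging to a model of type at most $k$, a static multiplicity one plane, or the empty flow.
\end{theorem}

\begin{theorem}[{Canonical neighbourhoods, \cite[Theorem 1.15]{BL}}]\label{thm:canon}
For each $\eps_0\in(0,\frac12)$ there is a $\delta>0$ with the following property. Suppose the slice of a flow at time $t_0-r^2$, centred at $x_0$ and dilated by $r^{-1}$, is $\delta$-close in $C^{\lfloor1/\delta\rfloor}(B_{1/\delta})$ to a cylinder $\R^j\times\Sp^{n-j}(\sqrt{2(n-j)})$ with $j\leq k$. Put $I=[t_0-r^2,\,t_0-r^2+\eps_0^{-1}r^2]$. Then in $B(x_0,r)\times I$:
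\begin{enumerate}[(a)]
\item the support is the graph of a continuous function $u:B(x_0,r)\to I$;
\item every singular point has type at most $k$;
\item every regular point has $H\neq0$. After rescaling about it so that $|H|=1$, the flow is $\eps_0$-close in $C^{\lfloor1/\eps_0\rfloor}$ to a model of type at most $k$, on $B_{1/\eps_0}\times[-1/\eps_0,0]$, as far back as the flow is defined.
\end{enumerate}
\end{theorem}

Near a regular point with $H\neq0$, any flow is the graph $t=u(x)$ of its smooth \emph{arrival time}. With $\nu$ the unit normal opposite to the mean curvature vector, so that $H>0$,
\begin{equation}\label{eq:arrival}
Du=-\nu/H,\qquad D^2u|_{\nu^\perp}=-A/H.
\end{equation}
The full Hessian $D^2u$ is invariant under parabolic rescaling. By the evolution equation for $H$, it is a continuous function of $\nu$, $A$, $\nabla A$ and $\nabla^2A$. We write $\tr_P$ for the trace of a bilinear form on a subspace $P$.

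\begin{defn}[Families]\label{def:linear}
A \emph{family of compact manifolds} $\{E^s\}_{s\in S}$ is a fibre bundle over $S$ with smooth fibres. Functions, metrics and maps on it are smooth on each fibre, with all derivatives continuous in $s$. A family of compact submanifolds of Euclidean space defines such a bundle.

The family is \emph{linear} if there are a Euclidean vector bundle $\zeta\to S$ and a family of diffeomorphisms from the unit discs $D(\zeta_s)$ to $E^s$. If $G$ acts on the fibres, we require that $G$ act orthogonally on the fibres of $\zeta$ and that the diffeomorphisms be equivariant.
\end{defn}

\section{Definitions for Surgery in Families}

\begin{defn}[Trace]
A \emph{trace from $M$} is a smooth, compact, embedded hypersurface $W\subset\R^{n+1}\times[0,\infty)$ that meets $\{t=0\}$ transversally, exactly in its boundary $M\times\{0\}$. Its \emph{critical points} are those of $t|_W$.
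\end{defn}

For $M\in\G_k$, let $\Omega_\Lambda\subset W(M)$ consist of the singular points and the regular points with $|H|>\Lambda$. The constants $c>0$ and $C_j<\infty$ in the next definition depend only on $n$ and $j$. They are fixed in Sections 4 and 5.

\begin{defn}[$(k,\Lambda)$-flow with surgery]\label{def:surgery}
A trace $W$ from $M\in\G_k$ is a \emph{$(k,\Lambda)$-flow with surgery} if there is a homeomorphism $\Phi:W(M)\to W$, of the form $\Phi(x,t)=(x,t')$, with the following properties.
\begin{enumerate}[(i)]
\item $\Phi$ is the identity outside $\Omega_\Lambda$, and $|t'-t|\leq C_0\Lambda^{-2}$ everywhere.
\item Near each point of $\Phi(\overline{\Omega_\Lambda})$, the trace $W$ is a graph $t=v(x)$. At that point,
\begin{equation}\label{eq:surgery}
\tr_PD^2v\leq-c\ \text{ for every $(k+1)$-plane $P\subset\R^{n+1}$},\qquad |D^jv|\leq C_j\Lambda^{j-2}\ \ (j\geq1).
\end{equation}
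\end{enumerate}
\end{defn}

\begin{remark}
Outside $\Phi(\overline{\Omega_\Lambda})$ the trace is a smooth mean curvature flow. Hence \eqref{eq:surgery} holds at every critical point. At the other points of the surgery region, the slices move with speed $|Dv|^{-1}$ and have second fundamental form $-D^2v/|Dv|$. They are therefore uniformly $(k+1)$-convex, and their speed is comparable to their mean curvature.
\end{remark}

\begin{remark}
At a critical point, $D^2v$ has at most $k$ non-negative eigenvalues. For a single $M$, a small perturbation makes $t$ a Morse function with indices at least $n+1-k$, as in \cite{BSW}. For $k=1$ these critical points are the cutting of a neck and the vanishing of a sphere.
\end{remark}

\begin{example}
In families we must allow degenerate critical points. Near the origin of $\R^n\times\R$, the functions $v^s(y,z)=-|y|^2+z^3/3-sz$ are uniformly 2-concave. For $s<0$ a tip retracts smoothly. For small $s>0$ a small sphere is cut off and then vanishes.
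\end{example}

\section{Concavity and Stability}

For a regular point $X=(x,t)$, let $\varrho(X)$ be the supremum of those $r$ for which the flow is smooth in $B(x,r)\times(t-r^2,t]$, with $|A|\leq r^{-1}$.

\begin{lemma}\label{lem:models}
There is a constant $c_1=c_1(n)>0$ such that, at every regular point of a model of type at most $k$,
\[
\varrho\geq c_1/H,\qquad |D^2u|\leq c_1^{-1},\qquad \tr_PD^2u\leq-c_1\quad\text{for every $(k+1)$-plane $P$.}
\]
\end{lemma}

\begin{proof}
Suppose the first inequality fails for every $c_1$. After rescaling, there are models with $\varrho(0,0)=1$ and $H(0,0)\to0$. A subsequential limit is smooth at the origin and has $H=0$ there. By Theorem \ref{thm:models} it is a multiplicity one plane. Local regularity \cite{W05} then gives $\varrho(0,0)\to\infty$, a contradiction.

It follows that the models of type at most $k$ with $H(0,0)=1$ form a compact set, for smooth convergence near the origin. The Hessian $D^2u(0)$ is continuous on this set. The other two inequalities therefore follow from the next claim.

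\begin{claim}
On a model of type $j$, we have $D^2u\leq0$, and the kernel of $D^2u$ has dimension at most $j$.
\end{claim}

Write the model as $\R^l\times N_t$ with $l$ maximal. By the strong maximum principle for $A$, the hypersurfaces $N_t$ are strictly convex. The tangent flow at $-\infty$ is invariant under $\R^l$, so $l\leq j$. By \eqref{eq:arrival}, $D^2u$ is negative definite on the tangent spaces of $N_t$.

Suppose $N_t$ translates with velocity $e$. Then $u(x+\tau e)=u(x)+\tau$. So $e$ is transverse to $N_t$ and lies in the kernel of $D^2u$. Hence $D^2u\leq0$, with kernel $\R^l\oplus\R e$. The tangent flow at $-\infty$ is also invariant in the direction $e$, so $l+1\leq j$.

Otherwise $N_t$ is compact. Following \cite{An}, parametrise it by its Gauss map, as $x(z,t)$ with $z$ in the unit sphere $(\Sp^{n-l},\bar g)$. Put $q=\partial_tH(z,t)$. Differentiating $Du(x(z,t))=-z/H$ in $t$, and using $\langle\partial_tx,z\rangle=-H$, gives
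\[
D^2u(\partial_tx,w)=0\quad(w\perp z),\qquad D^2u(\partial_tx,\partial_tx)=-q/H.
\]
It remains to show $q>0$. Hamilton's Harnack inequality \cite{Ham} gives $q\geq0$, since the flow is ancient.

Let $h$ be the support function and let $\mathfrak r=\bar\nabla^2h+h\bar g>0$. Then $\partial_th=-H=-\tr\mathfrak r^{-1}$. Differentiating twice,
\[
\partial_tq=\tr\big(\mathfrak r^{-2}(\bar\nabla^2q+q\bar g)\big)+2\tr\big(\mathfrak r^{-1}\dot{\mathfrak r}\,\mathfrak r^{-1}\dot{\mathfrak r}\,\mathfrak r^{-1}\big),
\]
and the last term is non-negative. If $q$ vanished at some time $t_0$, the strong maximum principle would give $q\equiv0$ for $t\leq t_0$. Then $H$ would be bounded below by a positive constant on $(-\infty,t_0]$. For very negative $t$, the hypersurface $N_t$ would enclose a ball of radius comparable to $|t|$. Such a ball survives for a time comparable to $t^2$, which contradicts the extinction of $N_t$. This proves the claim and the lemma.
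\end{proof}

\begin{remark}
The equivalence between the Harnack inequality and concavity of the arrival time is known; see \cite{BoL}. A count of negative eigenvalues on the models is used in \cite{BSW}. We need the uniform trace inequality because, unlike a bound on the index, it survives averaging.
\end{remark}

\begin{prop}[Uniform graphical neighbourhoods]\label{prop:boxes}
There are constants $c>0$ and $b_j<\infty$ $(j\geq2)$, depending only on $n$ and $j$, with the following property. Each $M\in\G_k$ has an open neighbourhood $\mathcal U\subset\mathcal E$ contained in $\G_k$. Moreover, there are $\Lambda_0<\infty$ and finitely many boxes
\[
Q_a=B(x_a,4\rho_a)\times(t_a-\theta_a,t_a+\theta_a),\qquad \theta_a<t_a,
\]
such that the following hold for every $M'\in\mathcal U$.
\begin{enumerate}[(i)]
\item $W(M')\cap Q_a$ is the graph of a function $u_a:B(x_a,4\rho_a)\to(t_a-\theta_a/2,t_a+\theta_a/2)$.
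\item Every point of $W(M')$ that is singular, or has $|H|\geq\Lambda_0$, lies on the graph of some $u_a$ over $B(x_a,\rho_a)$.
\item Each $u_a$ is $C^{1,1}$. Its critical points correspond exactly to the singular points, and form a null set. Away from them,
\[
|D^2u_a|\leq b_2,\qquad \tr_PD^2u_a\leq-2c\quad\text{for every $(k+1)$-plane $P$.}
\]
\item Wherever $0<|Du_a|^2\leq u_a$, we have $|D^ju_a|\leq b_j|Du_a|^{2-j}$ for all $j\geq2$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $c=c_1/4$ and $b_2=2/c_1$. By Lemma \ref{lem:models} we can fix $\eps_0=\eps_0(n)$ so that any point as in Theorem \ref{thm:canon}(c) satisfies the two inequalities in (iii), and also
\begin{equation}\label{eq:scale}
\varrho\geq c_2(n)\min\{|H|^{-1},\sqrt t\,\}.
\end{equation}
Let $\delta$ be given by Theorem \ref{thm:canon}.

Let $(x_0,t_0)$ be a singular point of $W(M)$. Choose $r$ with $r^2<t_0$ so that the hypothesis of Theorem \ref{thm:canon} holds with $\delta/2$ in place of $\delta$. By Theorem \ref{thm:flows}, it holds with $\delta$ for every flow from every $M'$ close enough to $M$. Let $u$ and $u'$ be the resulting functions for $M$ and $M'$. Hausdorff convergence of the supports shows that $u'\to u$ locally uniformly as $M'\to M$.

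Put $\theta=r^2$, and choose $\rho<r/4$ so that $|u-t_0|<\theta/4$ on $\overline B(x_0,4\rho)$. Then (i) holds in the corresponding box for all $M'$ near $M$.

The singular set of $W(M)$ is compact, so finitely many of the smaller boxes $B(x_a,\rho_a)\times(t_a-\theta_a,t_a+\theta_a)$ cover it. The part of $W(M)$ outside them is compact and regular. By Theorem \ref{thm:flows}, all flows from nearby $M'$ are regular outside these boxes, with uniformly bounded curvature. This gives (ii). With Theorem \ref{thm:canon}(b), it also gives $\mathcal U\subset\G_k$.

Item (iv) follows from \eqref{eq:scale} and the interior estimates for derivatives of $A$. It remains to prove the regularity statement in (iii). Let $Z$ be the projection to $\R^{n+1}$ of the singular points in $Q_a$. It is relatively closed, and $\Hm^n(Z)=0$ by Theorem \ref{thm:flows}(b). Define $\omega=Du_a$ off $Z$, where it is non-zero, and $\omega=0$ on $Z$.

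We show that $\omega$ is continuous. Otherwise there are $x_i\to x\in Z$ at which $|H|=|\omega|^{-1}$ stays bounded. By \eqref{eq:scale}, the curvature is then bounded in a backwards parabolic neighbourhood of $(x,u_a(x))$. This contradicts the cylindrical tangent flow there.

On any segment, $\omega$ is continuous and has derivative bounded by $b_2$ wherever it is non-zero. So $\omega$ is $b_2$-Lipschitz. Almost every line in a given direction misses $Z$, so $\omega$ is the weak gradient of the continuous function $u_a$. Hence $u_a\in C^{1,1}$ and $Du_a=\omega$.
\end{proof}

\section{Existence and Convergence of Flows with Surgery}

Fix a smooth radial function $\eta\geq0$ on $\R^{n+1}$, supported in the unit ball and with integral one. Put $\eta_r=r^{-n-1}\eta(\cdot/r)$. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$. A constant $\sigma=\sigma(n)\in(0,1)$ will be chosen in Claim \ref{cl:est}.

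\begin{proof}[Proof of Theorem \ref{thm:main}]
Openness is part of Proposition \ref{prop:boxes}. We first work in one neighbourhood $\mathcal U$ from that proposition. Choose $\Lambda_1\geq\Lambda_0$ so that, for every $a$,
\[
\Lambda_1^{-1}<\rho_a,\qquad 4\Lambda_1^{-2}<t_a-\theta_a,\qquad b_2\Lambda_1^{-2}<\theta_a/4.
\]
For $M\in\mathcal U$ and $\Lambda\geq\Lambda_1$, put $r=\sigma/\Lambda$ and define, on $B(x_a,3\rho_a)$,
\begin{equation}\label{eq:formula}
v_a=u_a+\chi(\Lambda|Du_a|)\,(u_a*\eta_r-u_a).
\end{equation}
Since $\eta$ is radial, Taylor's formula gives $|v_a-u_a|\leq b_2\Lambda^{-2}$. We put $C_0=b_2$.

\begin{claim}\label{cl:est}
If $\sigma$ is small enough, then $v_a$ is smooth and satisfies \eqref{eq:surgery} wherever $\Lambda|Du_a|\leq1$.
\end{claim}

\begin{proof}
We drop the index $a$. On the open set $\{\Lambda|Du|<\frac12\}$ we have $v=u*\eta_r$. On the open set $\{Du\neq0\}$ every term of \eqref{eq:formula} is smooth. So $v$ is smooth.

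On the first set, $D^2v=(D^2u)*\eta_r$. The trace inequality therefore follows from Proposition \ref{prop:boxes}(iii). We also have $|Dv|\leq|Du|+b_2r$, and $|D^jv|\leq C(n,j)r^{2-j}$ for $j\geq2$.

Now suppose $\frac12\leq\Lambda|Du(x)|\leq1$, and take $\sigma\leq1/(4b_2)$. Then $\frac14\leq\Lambda|Du|\leq2$ on $B(x,r)$. By Proposition \ref{prop:boxes}(iv), $|D^ju|\leq C\Lambda^{j-2}$ on this ball for $j\geq1$. Here and below, $C$ depends only on $n$ and $j$. Hence, at $x$ and for $j\geq0$,
\[
|D^j(u*\eta_r-u)|\leq r\sup_{B(x,r)}|D^{j+1}u|\leq C\sigma\Lambda^{j-2},\qquad \big|D^j\big(\chi(\Lambda|Du|)\big)\big|\leq C\Lambda^j.
\]
The product rule gives $|D^j(v-u)|\leq C\sigma\Lambda^{j-2}$. Fix $\sigma$ so that $|D^2(v-u)|\leq c/(n+1)$. Then $\tr_PD^2v\leq-c$. With $\sigma$ fixed, the estimates above determine the constants $C_j$.
\end{proof}

For $X=(x,t)\in\Omega_\Lambda$, choose $a$ as in Proposition \ref{prop:boxes}(ii) and set $\Phi(X)=(x,v_a(x))$. Set $\Phi(X)=X$ on the rest of $W(M)$.

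The graph of $u_a$ over $B(x,r)$ is the connected component of $X$ in $W(M)\cap(B(x,r)\times\R)$. So $\Phi(X)$ depends only on $W(M)$, $\Lambda$ and $X$, and not on the boxes. We define
\[
W_\Lambda(M)=\Phi(W(M)).
\]
The construction commutes with isometries because $\eta$ is radial.

\begin{claim}
$W_\Lambda(M)$ is a $(k,\Lambda)$-flow with surgery, and depends continuously on $(M,\Lambda)$.
\end{claim}

\begin{proof}
Let $Q_a'=B(x_a,3\rho_a)\times(t_a-3\theta_a/4,t_a+3\theta_a/4)$. The map $\Phi$ moves points only in time, and by less than $\min_a\theta_a/4$. Thus $\Phi^{-1}(Q_a')\subset Q_a$, and $W_\Lambda(M)\cap Q_a'$ is exactly the graph of $v_a$.

There is a compact subset of $\bigcup_aQ_a'$, independent of $M$ and $\Lambda$, that contains $\Omega_\Lambda$ and its image. Outside this set, $W_\Lambda(M)$ is the regular part of the flow. So $W_\Lambda(M)$ is a trace and $\Phi$ is a homeomorphism onto it. Claim \ref{cl:est} gives \eqref{eq:surgery}.

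Let $(M_i,\Lambda_i)\to(M,\Lambda)$. Outside the compact set just described, the traces converge smoothly by Theorem \ref{thm:flows}. The functions $u_{a,i}$ converge locally uniformly to $u_a$, so their convolutions converge smoothly. The uniform $C^{1,1}$ bound gives $u_{a,i}\to u_a$ in $C^1_{\mathrm{loc}}$, and this convergence is smooth on $\{Du_a\neq0\}$.

Near a point with $\Lambda|Du_a|<\frac12$, the function $v_{a,i}$ equals the convolution for large $i$. Near any other point, every term of \eqref{eq:formula} converges smoothly. Hence $v_{a,i}\to v_a$ smoothly.
\end{proof}

The Hausdorff distance from $W_\Lambda(M)$ to $W(M)$ is at most $C_0\Lambda^{-2}$. For $\Lambda\geq1$, the measure of their symmetric difference is at most
\[
C(n)\sum_a\big|\{x\in B(x_a,\rho_a):|Du_a(x)|<\Lambda^{-1}\}\big|.
\]
This tends to zero along any sequence $M_i\to M$, $\Lambda_i\to\infty$. Indeed, $Du_{a,i}\to Du_a$ uniformly on these balls, and $\{Du_a=0\}$ is null. This proves uniform convergence on compact sets.

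Finally, $\G_k$ is metrisable. Take a locally finite partition of unity $\{\varphi_\alpha\}$ subordinate to the neighbourhoods $\mathcal U_\alpha$, with thresholds $\Lambda_{1,\alpha}$, and put $H_{\min}=1+\sum_\alpha\varphi_\alpha\Lambda_{1,\alpha}$. If $\Lambda\geq H_{\min}(M)$, then $M\in\mathcal U_\alpha$ and $\Lambda>\Lambda_{1,\alpha}$ for some $\alpha$. The constructions agree on overlaps, since they do not depend on the boxes.
\end{proof}

We now prove the general part of Theorem \ref{thm:smooth}. We push $M^s$ along a space-time vector field that contracts the volume of hypersurfaces near the critical points.

\begin{theorem}\label{thm:tubes}
Let $\{M^s\}_{s\in S}$ be a family in $\G_k$. There are $T_0,R<\infty$ with the following property. For every $\eps>0$ there is a family of smooth isotopies $N^s_t\subset B(0,R)$, $t\in[0,T_0]$, starting at $M^s$ and stationary near $t=T_0$, such that
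\[
\Hm^{n+1}(N^s\triangle W(M^s))<\eps,\qquad \Hm^n(N^s_{T_0})<\eps.
\]
\end{theorem}

\begin{proof}
Choose $R$ and $T_0$ with $W(M^s)\subset B(0,R-1)\times[0,T_0-2]$ for all $s$. Fix $\Lambda$ so large that $W^s=W_\Lambda(M^s)$ lies in $\{t<T_0-1\}$ and $\Hm^{n+1}(W^s\triangle W(M^s))<\eps/2$. Let $\mathcal C^s$ be the critical set of $W^s$. The set $\mathcal C=\{(s,X):X\in\mathcal C^s\}$ is compact. We usually omit $s$ below; all choices are continuous in $s$, and all constants are uniform in $s$.

Near a point of $\mathcal C$, write $W=\{t=v(x)\}$ and consider the vector field
\[
Dv(x)+\big(|Dv(x)|^2+(t-v(x))^2\big)\partial_t.
\]
It is tangent to $W$, and its $t$-component is positive off $\mathcal C$. On $\mathcal C$ it vanishes and has derivative $D^2v\oplus0$. Near any other point of $W$, take a field tangent to $W$ with $t$-component one. Away from $W$, take $\partial_t$.

A partition of unity gives a family of fields $Y$ on $\R^{n+1}\times[0,T_0]$ such that:
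\begin{itemize}
\item $Y$ is tangent to $W$, and $dt(Y)>0$ off $\mathcal C$;
\item $Y=0$ and $DY=D^2v\oplus0$ on $\mathcal C$;
\item $Y=\partial_t$ for $|x|\geq R$ and near $t=T_0$.
\end{itemize}

\begin{claim}\label{cl:jac}
There is a $C_*<\infty$ with the following property. Let $\varphi\geq0$ satisfy $|D\varphi|\leq c/4$. Then the time-$\tau$ flow of $Y+\varphi\partial_t$, where defined, multiplies $(n+1)$-dimensional volume elements by at most $C_*e^{-c\tau/4}$ for $\tau\geq0$.
\end{claim}

\begin{proof}
The logarithmic derivative of the volume element of a hyperplane $P\subset\R^{n+2}$ is the divergence of the field along $P$. On $\mathcal C$, the divergence of $Y$ along $P$ is at most the sum of the $n+1$ largest eigenvalues of $D^2v\oplus0$. This equals the sum of the $n$ largest eigenvalues of $D^2v$. Since $k+1\leq n$, it is at most $-c$ by \eqref{eq:surgery}.

So there is a neighbourhood $U$ of $\mathcal C$, independent of $\varphi$, on which $Y+\varphi\partial_t$ has divergence at most $-c/4$ along every hyperplane. Outside $U$ these divergences are bounded, and $dt(Y)\geq a_0$ for some $a_0>0$. As $t$ is non-decreasing along orbits, an orbit spends parameter time at most $T_0/a_0$ outside $U$. Integrating proves the claim.
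\end{proof}

Let $\psi_\tau$ be the flow of $Y$. For $L>0$, put
\[
\Gamma_L=\{\psi_\tau(x,0):x\in M,\ 0\leq\tau\leq L\}\subset W.
\]
These sets form a compact family disjoint from $\mathcal C$, since $Y$ vanishes on $\mathcal C$. Choose $\varphi\geq0$ positive on $\mathcal C$ and supported in a small neighbourhood of $\mathcal C$ that misses $\Gamma_L$. Scale it so that $|D\varphi|\leq c/4$.

The field $Y'=Y+\varphi\partial_t$ has $dt(Y')>0$ everywhere. So $Y'/dt(Y')$ generates an isotopy of $\R^{n+1}$, supported in $\overline B(0,R)$. Let $N_t$ be the image of $M$ at time $t$. Then $\Gamma_L\subset N\cap W$.

Let $\psi'_\tau$ be the flow of $Y'$. The track $N$ is parametrised by $\Psi(x,\tau)=\psi'_\tau(x,0)$. We have $\partial_\tau\Psi=D\psi'_\tau(Y'(x,0))$, so Claim \ref{cl:jac} bounds the Jacobian of $\Psi$ by $Ce^{-c\tau/4}$. Here $C$ is independent of $L$. Integrating over $\tau>L$,
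\[
\Hm^{n+1}(N\setminus\Gamma_L)\leq Ce^{-cL/4}.
\]
A point of $W\setminus\Gamma_L$ can be flowed backwards by $Y$ for time $L$ without leaving $W$. Thus $W\setminus\Gamma_L\subset\psi_L(W)$. Claim \ref{cl:jac} with $\varphi=0$ gives
\[
\Hm^{n+1}(W\setminus\Gamma_L)\leq Ce^{-cL/4}.
\]
Every orbit of $Y'$ from $M$ reaches $t=T_0$ at a parameter time greater than $L$. Since $Y'=\partial_t$ there, the Jacobian of the map $M\to N_{T_0}$ equals that of $\Psi$. Hence $\Hm^n(N_{T_0})\leq Ce^{-cL/4}$. Taking $L$ large proves the theorem.
\end{proof}

The curvature bound in Theorem \ref{thm:smooth} follows from the compactness of $S\times[0,T_0]$. Only the final assertion of that theorem remains.

\section{Applications of the Surgery}

We first turn 2-convexity at the critical points of a function into negative curvature. The link between 2-convex boundaries and upper curvature bounds goes back to \cite{Gr,ABB}, and the exponential conformal factor below is a standard device.

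\begin{lemma}\label{lem:negative}
Let $(E^s,g^s)$ be a family of compact Riemannian manifolds of dimension $m\geq3$, with connected, simply connected boundaries. Let $f^s:E^s\to\R$ be a family of functions such that:
\begin{enumerate}[(a)]
\item $\partial_\nu f^s>0$ on $\partial E^s$, where $\nu$ is the outward normal;
\item $\tr_P\nabla^2f^s>0$ for every 2-plane $P$ at every critical point of $f^s$.
\end{enumerate}
Then $\{E^s\}$ is linear. If $G$ acts on the fibres preserving $g^s$ and $f^s$, the family is equivariantly linear.
\end{lemma}

\begin{proof}
By (b), $f$ has no interior local maximum. So $E$ has no closed component, and is connected. A $C^2$-small interior perturbation makes $f$ a Morse function with indices at most one. By (a), $E$ is then obtained from a collar of $\partial E$ by attaching handles of index at least $m-1\geq2$. Hence $E$ is simply connected.

We return to the original $f$, and add a constant so that $f\geq0$. By (b) and compactness, there are $\lambda_0,c_3>0$ such that
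\[
\tr_P\nabla^2f+\lambda_0|\nabla f|^2\geq c_3
\]
for all $s$, at all points and for all 2-planes $P$. For $\lambda\geq\lambda_0$, put $\phi=e^{\lambda f}\geq1$ and $\tilde g=e^{2\phi}g$. Write $\nabla^P$ and $\nabla^\perp$ for the components of a gradient along and orthogonal to $P$. The formula for a conformal change gives
\begin{align*}
e^{2\phi}\sec_{\tilde g}(P)&=\sec_g(P)-\tr_P\nabla^2\phi-|\nabla^\perp\phi|^2\\
&=\sec_g(P)-\lambda\phi\big(\tr_P\nabla^2f+\lambda|\nabla^Pf|^2+\lambda\phi|\nabla^\perp f|^2\big)\\
&\leq\sec_g(P)-\lambda c_3.
\end{align*}
The second fundamental form of $\partial E$ becomes $e^\phi(A+\lambda\phi\,(\partial_\nu f)\,g)$. For one large $\lambda$, every $(E^s,\tilde g^s)$ therefore has negative curvature and strictly convex boundary.

The Cartan--Hadamard theorem applies to such simply connected manifolds; see \cite[Section 3.8]{PSU}. Any two points are joined by a unique geodesic. The geodesic from an interior point $p$ in a unit direction $w$ meets $\partial E$ transversally, after a finite length $\ell(w)$. The map $\exp_p$ is a diffeomorphism from the star-shaped domain $\{\tau w:0\leq\tau\leq\ell(w)\}$ onto $E$.

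We take $p=p_s$ to be the centre of mass, the minimum point of $x\mapsto\int_Ed_{\tilde g}(x,y)^2\,dy$. This function is strictly convex, and its outward derivative on $\partial E$ is positive. So $p_s$ is unique and interior. It is therefore continuous in $s$ and fixed by $G$. By transversality, $\ell$ is smooth in $w$, with derivatives continuous in $s$.

Choose a constant $0<\ell_0<\min\ell$. Choose a smooth non-decreasing function $\beta$ on $[0,1]$ that vanishes near $0$ and has $\beta(1)=1$. The maps
\[
\tau w\longmapsto\exp_{p_s}\big((\ell_0\tau+(\ell(w)-\ell_0)\beta(\tau))\,w\big),\qquad |w|=1,\quad 0\leq\tau\leq1,
\]
are the required equivariant diffeomorphisms from the unit discs of $\zeta_s=T_{p_s}E^s$ to $E^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Let $K^s$ be the compact domain bounded by $M^s$. By van Kampen's theorem in $\Sp^{n+1}$, it is simply connected. Fix $\Lambda\geq\max_sH_{\min}(M^s)$ and put $W^s=W_\Lambda(M^s)$. By Theorem \ref{thm:main}, this is a family of $G$-invariant traces. Every construction below is $G$-invariant.

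The slices of $W^s$ form a smooth isotopy for a uniform short time. We reparametrise this isotopy so that it is stationary near $t=0$. Then $W^s$ is a product $M^s\times[0,t_1]$ near its boundary, and is unchanged near its critical points.

\begin{claim}\label{cl:W}
The family $\{W^s\}$ is linear.
\end{claim}

\begin{proof}
Apply Lemma \ref{lem:negative} with the induced metric and $f=-t$. Condition (a) is clear. At a critical point, the tangent space is $\R^{n+1}$ and $\nabla^2f=-D^2v$. So (b) is \eqref{eq:surgery} with $k=1$.
\end{proof}

We close up $W^s$ with a copy of $K^s$. Let $d_0>0$ be smaller than the normal injectivity radius of every $M^s$. Choose a continuous non-decreasing function $\gamma$ on $[0,\infty)$ with $\gamma(0)=0$, smooth and positive on $(0,\infty)$, and constant on $[d_0/2,\infty)$. We require that its graph join the half-line $\{0\}\times(-\infty,0]$ smoothly. Put
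\[
F^s=\{(x,-\gamma(\operatorname{dist}(x,M^s))):x\in K^s\},\qquad \Sigma^s=W^s\cup F^s.
\]
Then $\{\Sigma^s\}$ is a family of smooth closed hypersurfaces of $\R^{n+2}$. Reparametrising the collar gives a family of diffeomorphisms $F^s\cong K^s$. Since $W^s$ is a disc, $\Sigma^s$ is connected and simply connected. Let $\mathcal K^s$ be the compact region it bounds, and let $\nu$ be the outward normal.

\begin{claim}\label{cl:K}
The family $\{\mathcal K^s\}$ is linear.
\end{claim}

\begin{proof}
Consider a point of $\Sigma^s$ at which $\nu=\partial_t$. It does not lie on $F^s$, where $\langle\nu,\partial_t\rangle\leq0$. So it is a critical point of $W^s$, and $\mathcal K^s$ lies locally below the graph of $v$. The principal curvatures $\kappa_1\leq\dots\leq\kappa_{n+1}$ there are the eigenvalues of $-D^2v$. Hence $\kappa_1+\kappa_2\geq c$.

Choose a smooth function $\vartheta$ on $[0,\infty)$ with $\vartheta'(0)=-2$, with $\vartheta''>0$ on $[0,1)$, and with $\vartheta=0$ on $[1,\infty)$. Let $d$ be the distance to $\Sigma^s$. For small $\mu>0$, define a smooth function on $\mathcal K^s$ by
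\[
f=-t+\mu\,\vartheta(d/\mu).
\]
Where $d\geq\mu$ we have $Df=-\partial_t$. Where $d<\mu$ we have
\[
Df=-\partial_t+|\vartheta'(d/\mu)|\,\nu,
\]
with $\nu$ evaluated at the nearest point of $\Sigma^s$. In particular, $\partial_\nu f\geq1$ on $\Sigma^s$.

At a critical point of $f$, we must have $\nu=\partial_t$ and $d=\mu d_*$, where $d_*\in(0,1)$ is the unique solution of $\vartheta'(d_*)=-1$. The eigenvalues of $D^2f$ there are
\[
\frac{\vartheta''(d_*)}{\mu}\qquad\text{and}\qquad\frac{\kappa_i}{1-d\kappa_i}\geq\kappa_i\quad(1\leq i\leq n+1).
\]
The $\kappa_i$ are uniformly bounded. So for small $\mu$, any two of these eigenvalues have positive sum. Lemma \ref{lem:negative} applies with the Euclidean metric.
\end{proof}

By Claim \ref{cl:K}, the family $\Sigma^s=\partial\mathcal K^s$ is identified with the unit sphere bundle of a Euclidean vector bundle. By Claim \ref{cl:W}, it contains the linear family of discs $W^s$. Lemma \ref{lem:complement} shows that the complementary family $\{F^s\}$ is linear, and hence so is $\{K^s\}$. Lemma \ref{lem:straighten}, applied in the trivial bundle $S\times\R^{n+1}$, gives the required isotopies.
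\end{proof}

\begin{remark}
Outward necks correspond to critical points with $\nu=-\partial_t$. They produce no critical points of the function $f$ on $\mathcal K^s$. This is why the argument needs no information on how inward and outward necks are arranged.
\end{remark}

\begin{proof}[Completion of the proof of Theorem \ref{thm:smooth}]
Let $k=1$, and let each $M^s$ be connected and simply connected. Apply Theorem \ref{thm:tubes} with $\eps'=\eps/(2R+4)$. Running the resulting isotopy backwards and then using Theorem \ref{thm:top}, we obtain a family of isotopies $\{P^s_\tau\}_{\tau\in[0,1]}$ from $N^s_{T_0}$ to the unit sphere. We may take it smooth in $\tau$ and stationary near the endpoints.

Let $\lambda(t)$ decrease smoothly from $1$ to a small $\lambda_*>0$ on $[T_0,T_0+1]$, and be constant near both ends. Set
\[
N^s_t=\lambda(t)N^s_{T_0}\quad\text{on }[T_0,T_0+1],\qquad N^s_t=\lambda_*P^s_{t-T_0-1}\quad\text{on }[T_0+1,T_0+2].
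\]
The track of the first piece has measure at most
\[
\Hm^n(N^s_{T_0})\int(1+R|\lambda'|)\,dt\leq(1+R)\eps'.
\]
The track of the second has measure $O(\lambda_*^n)$, uniformly in $s$. For small $\lambda_*$ all the conclusions hold, with $T=T_0+2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smale}]
By \cite[Theorem 1.2 and Corollary 1.3]{BK2}, the flow from any embedded 2-sphere in $\R^3$ has only multiplicity one spherical and cylindrical singularities. So every such sphere lies in $\G_1$. By Theorem \ref{thm:top}, every map from $\Sp^m$, $m\geq0$, to the space of $G$-invariant spheres is null-homotopic. This space is a metrisable Fr\'echet manifold, with charts given by invariant normal graphs. It is therefore contractible, by \cite{Pa66}.
\end{proof}

\begin{remark}\label{rem:necessary}
The space of hypersurfaces isotopic to the round sphere is a classifying space for the concordance group of $D^n$. It is not weakly contractible for any $n\geq3$. This follows from \cite{Wa} and \cite{Hat} for $n=3$, and from \cite[Corollary 1.6]{BW} for $n\geq4$. Thus Theorem \ref{thm:top} fails in these dimensions without a hypothesis on the singularities. It shows that every homotopically non-trivial family of spheres has a member whose flow develops a singularity that is neither spherical nor a neck-pinch.
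\end{remark}

\appendix
\section{Families of Discs}

The following are parametrised forms of the disc theorem \cite{Pa60}. Let $\xi\to S$ be a Euclidean vector bundle, with $G$ acting orthogonally on its fibres. All discs are $G$-invariant, and linearity is meant equivariantly.

\begin{lemma}\label{lem:straighten}
Let $D^s\subset\xi_s$ be a linear family of discs of codimension zero. Then there is a family of smooth isotopies, through invariant discs, from $D^s$ to the unit disc of $\xi_s$.
\end{lemma}

\begin{proof}
Let $\iota_s:D(\zeta_s)\to D^s$ be the given diffeomorphisms. The point $\iota_s(0)$ is fixed by $G$, so after a translation we may assume $\iota_s(0)=0$. The embeddings
\[
w\longmapsto\lambda^{-1}\iota_s(\lambda w)=\int_0^1D\iota_s(\lambda\tau w)\,w\,d\tau
\]
are smooth in $\lambda\in[0,1]$. They join $\iota_s$ to the linear map $L_s=D\iota_s(0)$. The path $L_s(L_s^*L_s)^{-\tau/2}$, $\tau\in[0,1]$, joins $L_s$ to an isometry. Each step is equivariant and continuous in $s$.
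\end{proof}

\begin{lemma}\label{lem:complement}
Let $\Sigma^s$ be the unit sphere of $\xi_s$, and let $D^s\subset\Sigma^s$ be a linear family of discs of codimension zero. Then the family $\overline{\Sigma^s\setminus D^s}$ is linear.
\end{lemma}

\begin{proof}
Let $\iota_s:D(\zeta_s)\to D^s$ be the given diffeomorphisms, and put $p_s=\iota_s(0)$. Shrink the discs radially until they all miss $-p_s$. Stereographic projection from $-p_s$ then places them in the vector bundle with fibres $p_s^\perp$. Lemma \ref{lem:straighten} gives a family of isotopies from $D^s$ to the hemisphere centred at $p_s$.

Extend the normal velocity of the boundaries to a thin tubular neighbourhood, using a fixed cut-off of the distance. This gives a family of equivariant ambient isotopies of $\Sigma^s$. They carry $\overline{\Sigma^s\setminus D^s}$ to the hemisphere centred at $-p_s$. Stereographic projection from $p_s$ identifies this hemisphere with the unit disc of $p_s^\perp$.
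\end{proof}

\end{document}
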